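\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cl}{Claim}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\eps}{\varepsilon}

\title{Tight Bounds for Sparse Covering Integer Programs Online}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In an online \emph{covering integer program} (CIP), the rows of
\[ \min\{c^\top x \mid Ax\ge \mathbf 1,\ \mathbf 0\le x\le u,\ x\in\Z^n\} \]
are revealed one at a time, and no variable may ever be decreased. Gupta and Nagarajan gave an $O(\log k\cdot\log\ell)$-competitive algorithm, where $k$ and $\ell$ are the row and column sparsity of the non-negative matrix $A$.

We show that for all $k,\ell\ge3$ the optimal randomized competitive ratio is
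\[ \Theta\Big(\min\Big\{k,\ \ell,\ \ln\big(e+\tfrac{k}{\ln\ell}\big)\cdot\ln\big(e+\tfrac{\ell}{\ln k}\big)\Big\}\Big). \]
We also find the leading constant unless $k=\Theta(\ln \ell)$ or $\ell=\Theta(\ln k)$. For example, the ratio is $(1+o(1))\ln k\ln\ell$ when $k$ and $\ell$ are polynomially related. The algorithms run in polynomial time. The lower bounds hold for unweighted set cover and need no complexity assumption.

For set cover with $n$ sets and $m$ elements, we prove an unconditional $\Omega(\log m\log n)$ lower bound whenever $(\log\log m)^2\le\log n\le m^{1-\Omega(1)}$. This removes the $\log\log$ factors from a recent bound of Levin. For $m^{\eps}\le n\le 2^{m^{1/2-\eps}}$ the bound holds even if the set system is known in advance, which closes the gap left by Alon et al.\ in that range.
\end{abstract}

\section{Introduction}

We consider programs
\[ \min\ \sum_{i=1}^n c_ix_i\quad\text{subject to}\quad \sum_{i=1}^n a_{ij}x_i\ge1\ \ \forall j\in[m],\qquad x_i\in\{0,1,\dots,u_i\}\ \ \forall i\in[n], \]
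with non-negative data. Let $S_j$ be the support of row $j$. The \emph{row sparsity} $k$ bounds every $|S_j|$, and the \emph{column sparsity} $\ell$ bounds the number of supports that contain any one variable. Rows arrive online, and an algorithm must keep a non-decreasing integer solution that satisfies the rows seen so far. It is $R$-competitive if its expected cost is at most $R\cdot\opt$ on every fixed feasible input. In \emph{unweighted set cover} all $c_i$ and $u_i$ equal one and $a_{ij}\in\{0,1\}$, so the variables are the sets and the rows are the elements. We write $\log$ for $\log_2$.

Let $\rho(k,\ell)$ be the infimum of the competitive ratios of randomized algorithms that know $k$ and $\ell$ and may use unlimited computation. Gupta and Nagarajan~\cite{GN} proved $\rho(k,\ell)=O(\log k\log\ell)$. For $k,\ell\ge3$ put
\[ U=\ln\Big(e+\frac{k}{\ln\ell}\Big),\qquad V=\ln\Big(e+\frac{\ell}{\ln k}\Big). \]
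We prove the following.
\begin{itemize}
\item[(a)] $\rho(k,\ell)=\Theta(\min\{k,\ell,UV\})$ for all $k,\ell\ge3$. The upper bound is attained in polynomial time without knowledge of $k$ or $\ell$ (Theorems~\ref{thm:free} and~\ref{thm:theta}).
\item[(b)] $\rho(k,\ell)=UV\pm O(U\ln 2V+V\ln 2U)$, which is $(1+o(1))UV$ when $k/\ln\ell$ and $\ell/\ln k$ both tend to infinity. Moreover, $\rho=(1-o(1))k$ when $k=o(\ln\ell)$, and $\rho=(1-o(1))\ell$ when $\ell=o(\ln k)$ (Theorems~\ref{thm:upper} and~\ref{thm:lower}).
\item[(c)] In terms of $m$ and $n$ alone, the optimal ratio is $\Theta(\log n\cdot\log(2+m/\log n))$ whenever $(\log\log m)^2\le\log n\le m$ (Theorem~\ref{thm:mn}). For $m^\eps\le n\le2^{m^{1/2-\eps}}$, an $\Omega(\log m\log n)$ lower bound holds even in the \emph{known-instance} model, where the algorithm is given a list of $m$ rows and only some of them arrive (Theorem~\ref{thm:known}).
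\end{itemize}
We do not determine the leading constant when $k=\Theta(\ln\ell)$ or $\ell=\Theta(\ln k)$. Also, our bounds in terms of $m$ and $n$ do not match when $\log n=o((\log\log m)^2)$.

\medskip\noindent{\bf Our Techniques.}
The algorithm grows a fractional solution multiplicatively until a knapsack cover inequality holds with a factor $\lambda\approx V$ to spare. It stops earlier if the integer parts of the variables already satisfy the row. Because of this second rule, only the growth of a variable from about $\lambda/k$ times its optimal value to about its optimal value has to be paid for. This turns $\ln k$ into $U$, and the analysis needs no dual solution.

The lower bounds rest on one idea. We use instances whose variables split into many disjoint solutions, called classes. Given several such instances, the adversary matches their classes at random and presents rows that enforce the matching. The algorithm has to buy more variables, but the combined instance again splits into disjoint solutions. The step can therefore be repeated on the \emph{same} variables. Earlier product constructions multiply the number of variables by the size of a whole hard instance at each repetition, which is where a $\log\log$ factor is lost.

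\medskip\noindent{\bf Related Work.}
Alon et al.~\cite{AAABN} introduced online set cover. In the known-instance model they gave a deterministic $O(\log m\log n)$-competitive algorithm and a deterministic lower bound of $\Omega\big(\frac{\log m\log n}{\log\log m+\log\log n}\big)$. Feige and Korman~\cite{Korman} proved $\Omega(\log m\log n)$ for randomized \emph{polynomial-time} algorithms, assuming $\mathsf{NP}\not\subseteq\mathsf{BPP}$.

Unconditional randomized bounds beyond $\Omega(\log n)$ are recent. Doron-Arad and Naor~\cite{DN} proved $\Omega(\sqrt n)$ with exponentially many elements. Levin~\cite{Levin} then proved $\Omega\big(\frac{\log m\log n}{\log\log m+\log\log n}\big)$ for $\log^2m\le n\le 2^m$, with the set system unknown. (These papers use $m$ for sets and $n$ for elements.) Section~\ref{sec:mn} borrows two things from Levin: a random outer path that makes old purchases useless, which goes back to~\cite{Korman}, and the randomly labeled tree that we adapt in Section~\ref{sec:tree}. For $k=2$, Tang and Zhang~\cite{TZ} showed that the ratio $2$ cannot be beaten, even fractionally. For integral algorithms, Theorem~\ref{thm:lower} gives the corresponding statement for every $k$.

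\emph{Other online algorithms.}
Our fractional update is a variant of those in~\cite{BN,GN}, and a potential of the kind used in Lemma~\ref{lem:cost} appears in Anand et al.~\cite{AGKP}. Koufogiannakis and Young~\cite{KY} gave a deterministic $k$-competitive algorithm for CIPs. For set cover and multicover, Berman and DasGupta~\cite{BD} obtained the ratio $1+\log k\cdot\max\{5,\,2+\ln(\ell/\log k)\}$, so the factor $V$ is due to them in that case. Our upper bound extends it to general CIPs, replaces $\log k$ by $U$, and has the optimal constant.

\emph{Offline algorithms.}
Knapsack cover (KC) inequalities are due to Carr et al.~\cite{CFLP}. Ratios of $\ln\ell+O(\ln\ln\ell)$ for CIPs were obtained by Chen, Harris and Srinivasan~\cite{CHS} and by Chekuri and Quanrud~\cite{CQ}. As in~\cite{CQ,GN}, we repair a violated row by solving it as a separate knapsack problem.

\section{An Online Algorithm for CIPs}\label{sec:alg}

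We may assume that each $u_i$ is a positive integer. We may also assume $c_i>0$, since free variables can be fixed at their upper bounds. Let $x^*$ be an optimal integer solution. The algorithm has a parameter $\eps\le1/2$, with $1/\eps$ an integer, and parameters $\lambda_j\ge1$ and $\eta_j>0$ for each row $j$.

\subsection{The Fractional Solution}

We maintain a vector $w$ with $\mathbf 0\le w\le u$, initially zero.

\begin{quote}
{\bf Algorithm I.} When row $j$ arrives, repeat the following while $\sum_ia_{ij}\lfloor w_i\rfloor<1$.
\begin{itemize}
\item[(a)] Let $T=\{i\in S_j: w_i<u_i\}$ and $b=1-\sum_{i\in S_j\setminus T}a_{ij}u_i$. For $i\in T$ let $\alpha_i=\min\{1,a_{ij}/b\}$.
\item[(b)] If $\sum_{i\in T}\alpha_iw_i\ge\lambda_j$, stop processing this row.
\item[(c)] Otherwise set $w_i\gets w_i+\delta(\alpha_iw_i+\eta_j)/c_i$ for all $i\in T$. Here $\delta$ is the largest value that keeps $w\le u$ and satisfies $\delta\alpha_i/c_i\le\eps$ for all $i\in T$.
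\end{itemize}
\end{quote}

The loop condition implies $b>0$ and
\begin{equation}\label{eq:floor}
\sum_{i\in T}\alpha_i\lfloor w_i\rfloor\le\frac1b\sum_{i\in T}a_{ij}\lfloor w_i\rfloor<1 .
\end{equation}
On the other hand, $x^*$ satisfies the KC inequality
\begin{equation}\label{eq:kc}
\sum_{i\in T}\alpha_ix_i^*\ge1 .
\end{equation}
Indeed, $\sum_{i\in T}a_{ij}x^*_i\ge b$, and either $\alpha_i=a_{ij}/b$ for every $i\in T$ with $x_i^*>0$, or one term of~\eqref{eq:kc} is already at least $1$.

Each step either removes a variable from $T$, or multiplies $\alpha_iw_i+\eta_j$ by $1+\eps$ for the index $i$ maximizing $\alpha_i/c_i$. Since $\alpha_iw_i<\lambda_j$ before every step, a row takes $O\big(k+k\eps^{-1}\ln(1+\lambda_j/\eta_j)\big)$ steps. For all our parameter choices, this gives polynomially many arithmetic operations.

\begin{lemma}\label{lem:cost}
Suppose $\lambda_j+|S_j|\eta_j\le\Gamma$ and $\eta_j\ge\eta$ for all $j$. Then
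\[ c^\top w\ \le\ \Gamma\cdot\frac{1+\eps}{1-\eps}\cdot\ln\Big((1+\eps)\Big(1+\frac1{\eps\eta}\Big)\Big)\cdot\opt . \]
\end{lemma}
\begin{proof}
A step costs $\delta\sum_{i\in T}(\alpha_iw_i+\eta_j)\le\delta\Gamma$, so it suffices to bound the sum of the step lengths $\delta$.

Call $i\in T$ \emph{active} in a step if $w_i<x_i^*/\eps$ when the step begins. Since $x_i^*/\eps$ is an integer, an inactive $i\in T$ has $x_i^*\le\eps\lfloor w_i\rfloor$. By~\eqref{eq:floor}, the inactive variables contribute less than $\eps$ to~\eqref{eq:kc}. Hence
\[ \sum_{i\text{ active}}\min\{1,\alpha_ix_i^*\}\ge1-\eps . \]
For active $i$ define $\kappa_i=\delta\min\{1,\alpha_ix_i^*\}/(c_ix_i^*)$, so that
\begin{equation}\label{eq:charge}
(1-\eps)\,\delta\le\sum_{i\text{ active}}c_ix_i^*\kappa_i .
\end{equation}
We have $\kappa_i\le\delta\alpha_i/c_i\le\eps$ and $\kappa_ix_i^*\le\delta/c_i$. Thus the step raises $w_i$ by at least $\kappa_i(w_i+\eta x_i^*)$. In other words, it multiplies $w_i+\eta x^*_i$ by at least $1+\kappa_i$.

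This quantity starts at $\eta x_i^*$, never decreases, and is below $(\eta+1/\eps)x_i^*$ at the start of the last step in which $i$ is active. So the product of $1+\kappa_i$ over all steps in which $i$ is active is at most $(1+\eps)(1+\frac1{\eps\eta})$. Now use $\kappa_i\le(1+\eps)\ln(1+\kappa_i)$ and sum~\eqref{eq:charge} over all steps.
\end{proof}

\subsection{Online Rounding}

Draw independent uniform $\theta_i\in[0,1)$ once, and maintain $Z_i=\lfloor w_i+\theta_i\rfloor$. Then $Z$ is non-decreasing, $\lfloor w_i\rfloor\le Z_i\le u_i$, and $\E Z=w$.

If $Z$ violates row $j$ after Algorithm~I has processed it, we \emph{repair} the row by computing a $2$-approximate solution of the CIP that consists of row $j$ alone. This is a knapsack problem and can be approximated in polynomial time~\cite{KPP}. The repair costs at most $2\sum_{i\in S_j}c_ix_i^*$. The output is the coordinatewise maximum of $Z$ and all repairs.

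\begin{lemma}\label{lem:repair}
Row $j$ is repaired with probability at most $\lambda_je^{1-\lambda_j}\le2e^{-\lambda_j/2}$. If $\lambda_j\ge|S_j|+1$, it is never repaired.
\end{lemma}
\begin{proof}
If the loop ends because $\lfloor w\rfloor$ satisfies the row, then so does $Z$. By~\eqref{eq:floor} we have $\sum_{i\in T}\alpha_iw_i<1+|S_j|$ inside the loop, so this is the only way it can end when $\lambda_j\ge|S_j|+1$.

Suppose instead that it ends in step~(b). Then $Z_i=u_i$ on $S_j\setminus T$, so a violation implies $Y:=\sum_{i\in T}\alpha_iZ_i<1$. Write $Z_i$ as $\lfloor w_i\rfloor$ ones plus a Bernoulli variable. This expresses $Y$ as a sum of independent $[0,1]$-valued variables, with $\E Y\ge\lambda_j$. For $t=\ln\lambda_j$,
\[ \Pr[Y<1]\le e^t\,\E e^{-tY}\le e^t\exp\big(-\lambda_j(1-e^{-t})\big)=\lambda_je^{1-\lambda_j}.\qedhere \]
\end{proof}

The expected cost of all repairs is therefore at most
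\begin{equation}\label{eq:repairs}
2\,\opt\cdot\max_i\sum_{j:\,i\in S_j}\lambda_je^{1-\lambda_j}.
\end{equation}

\subsection{Setting the Parameters}

We use the following estimates, which are proved in Appendix~\ref{app}:
\begin{equation}\label{eq:est}
\tfrac12(e^U-e)\le \frac kV\le2Ue^U,\qquad \tfrac12(e^V-e)\le\frac\ell U\le2Ve^V .
\end{equation}

\begin{theorem}\label{thm:upper}
Given $k,\ell\ge3$, there is a polynomial-time randomized online algorithm for CIPs with competitive ratio $UV+O(U\ln2V+V\ln2U)$. Moreover, $\rho(k,\ell)\le\min\{k,\ell\}$.
\end{theorem}
\begin{proof}
Take $\eps=1/(\lceil U\rceil+1)$, $\lambda_j=\lambda=V+2\ln V$, and $\eta_j=\eps\lambda/k$. By Lemma~\ref{lem:cost} with $\Gamma=(1+\eps)\lambda$, and by~\eqref{eq:est},
\[ \frac{\E\,c^\top Z}{\opt}\le\frac{(1+\eps)^2}{1-\eps}\,\lambda\ln\Big(2+\frac{4Ue^U}{\eps^2}\Big)=(V+2\ln V)\big(U+O(\ln2U)\big). \]
By~\eqref{eq:repairs} and~\eqref{eq:est}, the repairs add at most
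\[ 2\ell\lambda e^{1-\lambda}\le2\cdot2UVe^V\cdot3V\cdot e^{1-V}V^{-2}=O(U) \]
to the ratio.

The bound $\rho\le k$ is the result of~\cite{KY}. For $\rho\le\ell$, solve each row optimally on its own and take the coordinatewise maximum, at cost at most $\sum_j\sum_{i\in S_j}c_ix_i^*\le\ell\cdot\opt$. A knapsack approximation scheme~\cite{KPP} achieves $(1+o(1))\ell$ in polynomial time.
\end{proof}

\begin{theorem}\label{thm:free}
There is a polynomial-time randomized online algorithm for CIPs that is $O(\min\{k,\ell,UV\})$-competitive and does not know $k$ or $\ell$.
\end{theorem}
\begin{proof}
Let $k_j$ and $\ell_j$ be the sparsities of the first $j$ rows, raised to $3$ if they are smaller. We simulate four algorithms, with $\eps=1/2$ throughout. To \emph{restart} means to begin a new run on the remaining rows while keeping earlier purchases.
\begin{enumerate}
\item Repair every row. The ratio is $2\ell$.
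\item Use $\lambda_j=|S_j|+1$ and $\eta_j=1$. There are no repairs, and the ratio is $O(k)$.
\item Let $\sigma$ be the least power of two with $\sigma\ge\ln\ell_j$, and restart whenever it changes. Use $\lambda_j=2\sigma$ and $\eta_j=\sigma/k_j$. Within a run, each variable is in at most $e^\sigma$ rows, so repairs cost $O(\opt)$. By Lemma~\ref{lem:cost}, the run has ratio $O(\sigma\ln(e+k/\sigma))$. Summing over the powers of two $\sigma\le2\ln\ell$ gives $O(U\ln\ell)$.
\item Let $\sigma$ be the least power of two with $\sigma\ge\ln k_j$, and restart whenever it changes. Use $\lambda_j=4\ln(e+\ell_j/\sigma)$ and $\eta_j=e^{-\sigma}$. The $t$-th row containing a given variable has $\ell_j\ge t$. So repairs add $O(\sum_t(e+t/\sigma)^{-2})=O(\sigma)$ to the ratio of a run. By Lemma~\ref{lem:cost}, the run has ratio $O(\sigma\ln(e+\ell/\sigma))$. Summing over $\sigma\le 2\ln k$ gives $O(V\ln k)$.
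\end{enumerate}
If $k\ge\ell$ then $U\ge\ln(k/\ln k)\ge\frac12\ln k$, and if $\ell\ge k$ then likewise $V\ge\frac12\ln\ell$. So one of the last two ratios is $O(UV)$.

After each row, raise the output so that it dominates the currently cheapest of the four solutions. When an algorithm is selected for the last time, its cost is at most the smallest of the four final costs. Hence the output costs at most four times that minimum.
\end{proof}

\section{A Matching Lower Bound}\label{sec:lower}

From here on, all instances are unweighted set cover instances. We identify a row with its support, and say that a variable is \emph{bought} when it is set to one. We write $(t)_+=\max\{t,0\}$.

Fix integers $k\ge q_1\ge\dots\ge q_\ell\ge1$ and a large integer $M$, and let $N=Mq_1\cdots q_\ell$. The adversary keeps a collection of disjoint \emph{components}, each consisting of disjoint \emph{classes} of variables. A variable is \emph{live} while it belongs to a class. Initially there are $N$ components, each with $q_1$ singleton classes.

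\begin{quote}
{\bf Round $j$}, for $j=1,\dots,\ell$. Write $q=q_j$. All random choices are uniform and independent.
\begin{itemize}
\item[(a)] Each component keeps a random set of $q$ of its classes and discards the rest.
\item[(b)] Split the components at random into ordered groups $(K_i)_{i\in\Z_q}$. Number the classes of each component by $\Z_q$ at random, and order each class at random.
\item[(c)] For each group, each $y\in\Z_q$ and each position $p$, present the row that contains, for every $i\in\Z_q$, the $p$-th variable of class $y+i$ of $K_i$.
\item[(d)] Merge each group into one component. Its class $y$ is the union of the classes numbered $y$ in the $K_i$.
\end{itemize}
\end{quote}

At any time all classes have the same size, and a choice of one class from each component has $N$ variables in total. A row in step~(c) uses every class number once. By induction, each class meets all rows ever presented inside its component, and so $\opt\le N$.

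Round $j$ presents $N$ disjoint rows of size $q_j$, which partition the live variables. In particular, the row sparsity is at most $k$ and the column sparsity is at most $\ell$.

\begin{lemma}\label{lem:rec}
Suppose some randomized algorithm is $R$-competitive for row sparsity $k$ and column sparsity $\ell$. Then there are $d_1,\dots,d_\ell\ge0$ with $\sum_jd_j\le R$ and
\[ d_j\ge(1-p_j)_+^{q_j},\qquad\text{where } p_j=\sum_{i<j}\frac{d_i}{q_i}. \]
\end{lemma}
\begin{proof}
Run the algorithm on the random instance above, whose distribution does not depend on the algorithm. Let $Nd_j$ be the expected number of live variables bought during round $j$. Then $\sum_jd_j\le R$.

Let $P_j$ be the fraction of the $Nq_j$ live variables, after step~(a) of round $j$, that were bought in earlier rounds. A live variable bought in round $i$ survives to round $j$ with probability $q_j/q_i$. Hence $\E P_j=p_j$.

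Condition on everything up to step~(a) of round $j$. There are $C\ge Mq_j$ components. Each row of the round is distributed as follows: sample $q_j$ components without replacement, and take a uniformly random live variable from each. Whatever the first $i<q_j$ samples are, the next variable is unbought with probability at least
\[ \frac{C(1-P_j)-i}{C}\ge1-P_j-\frac1M. \]
So the row misses all purchases of earlier rounds with probability at least $(1-P_j-1/M)_+^{q_j}$.

The $N$ rows are disjoint, so each such row forces a separate purchase. By convexity, $d_j\ge(1-p_j-1/M)_+^{q_j}$. Finally, let $M\to\infty$ and pass to a convergent subsequence of the vectors $(d_j)\in[0,R]^\ell$.
\end{proof}

\begin{theorem}\label{thm:lower}
Let a randomized algorithm be $R$-competitive for unweighted set cover with row sparsity $k$ and column sparsity $\ell$. Then:
\begin{itemize}
\item[(i)] $R\ge k\,(1-(k/\ell)^{1/k})$;
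\item[(ii)] $R\ge\ell\,(1-1/\lfloor k^{1/\ell}\rfloor)$;
\item[(iii)] if $U,V\ge10$, then $R\ge(1-2/U)(U-\ln U-3)(V-\ln V-2)$.
\end{itemize}
In particular, $\rho(k,\ell)\ge UV-O(U\ln2V+V\ln2U)$ for all $k,\ell\ge3$.
\end{theorem}
\begin{proof}
(i) Assume $R<k$, and take $q_j=k$ for all $j$. Then $p_j\le R/k$, so $k>R\ge\ell(1-R/k)^k$. Rearranging gives the bound.

(ii) Assume $h=\lfloor k^{1/\ell}\rfloor\ge2$, and take $q_j=h^{\ell-j}$. Then $d_j\ge1-q_jp_j=1-\sum_{i<j}d_ih^{i-j}$. Summing over $j$ gives $R\ge\ell-R/(h-1)$.

(iii) We may assume $R\le UV$. Put $Q=\lceil UV\rceil$, $\gamma=\ln(k/Q)$ and $\mu=V-\ln V-2$. By~\eqref{eq:est}, $k/V\ge e^U/4$ and $\ell/U\ge e^V/4$. Therefore
\[ \gamma\ge U-\ln U-3>0\qquad\text{and}\qquad R/\ell\le e^{-\mu}. \]
Take $q_j=\lceil Qe^{\gamma(\ell-j)/\ell}\rceil$. Then $Q\le q_j\le k$, and $q_j/q_i\le(1+1/Q)e^{-\gamma(j-i)/\ell}$ for $i<j$. Hence the numbers $z_j=q_jp_j$ satisfy
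\[ \sum_jz_j\le\Big(1+\frac1Q\Big)\frac{R}{e^{\gamma/\ell}-1}\le\frac{(Q+1)R\ell}{Q\gamma}. \]
The expression $(1-z/q)_+^q$ is non-decreasing in $q$, and it is convex and non-increasing in $z$. So
\[ e^{-\mu}\ge\frac R\ell\ge\frac1\ell\sum_j\Big(1-\frac{z_j}Q\Big)_+^Q\ge\Big(1-\frac{(Q+1)R}{Q^2\gamma}\Big)_+^Q . \]
Take $Q$-th roots and use $1-e^{-\mu/Q}\ge\mu/(Q+\mu)$. This gives
\[ R\ge\gamma\mu\cdot\frac{Q^2}{(Q+1)(Q+\mu)}\ge\gamma\mu\Big(1-\frac{1+\mu}Q\Big)\ge\gamma\mu\Big(1-\frac2U\Big). \]

The last assertion follows from (iii) when $U,V\ge10$. Otherwise it is trivial, since then $UV=O(U+V)$.
\end{proof}

\begin{theorem}\label{thm:theta}
For all $k,\ell\ge3$ we have $\rho(k,\ell)=\Theta(\min\{k,\ell,UV\})$.
\end{theorem}
\begin{proof}
The upper bound is Theorem~\ref{thm:free}. If $U,V\ge10$, then Theorem~\ref{thm:lower}(iii) gives $\Omega(UV)$.

If $U<10$, then $k=O(\ln\ell)$. Either $\ell=O(1)$ and there is nothing to prove, or $\ln(\ell/k)=\Omega(k)$ and part~(i) gives $\Omega(k)$.

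If $V<10$, then $\ell=O(\ln k)$. Part~(ii), applied with column sparsity $\min\{\ell,\lfloor\log k\rfloor\}$, gives $\Omega(\ell)$.
\end{proof}

\section{Lower Bounds for Instances of Bounded Size}\label{sec:mn}

The instances of Section~\ref{sec:lower} are sparse but very large. To bound $m$ and $n$, we need more economical ways of enforcing a matching between classes.

\medskip\noindent{\bf Gadgets.}
An \emph{$(L,q)$-gadget} has ground set $[L]\times[q]$. We call the first coordinate the \emph{slot} and the second the \emph{color}. The gadget consists of:
\begin{itemize}
\item a string $\xi$ of independent fair bits;
\item batches $R_0,\dots,R_J$ of rows, where $R_j$ depends only on the prefix $\xi_{\le j}$;
\item permutations $\pi_1,\dots,\pi_L$ of $[q]$, depending on $\xi$, such that for every color $y$ the \emph{transversal} $\{(i,\pi_i(y)):i\in[L]\}$ meets all rows of all batches.
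\end{itemize}
Its \emph{size} is the largest possible total number of rows. It has \emph{strength} $\gamma$ if $\E|X_J|\ge\gamma L$ for every random chain $X_0\subseteq\dots\subseteq X_J$ in which $X_j$ meets all rows of $R_j$, and $X_0,\dots,X_j$ are chosen before $\xi_{j+1}$ is tossed.

\subsection{Composing Gadgets}

Fix a gadget and integers $g,h\ge1$. Let $P=gh$ and $\omega=\lceil\log P\rceil$. The variables of the composed instance are the triples
\[ (\mathbf i,\mathbf y,\mathbf z)\in[L]^g\times[q]^h\times\{0,1\}^P . \]
A \emph{line in direction $d$} is a set of $L$ points of $[L]^g$ that agree outside coordinate $d$. There are $P$ passes, one for each $(r,d)\in[h]\times[g]$, in lexicographic order.

\begin{quote}
{\bf Pass $p$}, corresponding to $(r,d)$.
\begin{itemize}
\item[(a)] Toss a fair bit $\zeta_p$. A variable is \emph{live} in this pass if $z_t=\zeta_t$ for all $t\ge1$ with $p-\omega<t\le p$.
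\item[(b)] Take a fresh string for the gadget, and call its permutations $\pi^{r,d}_1,\dots,\pi^{r,d}_L$. All lines share this string.
\item[(c)] On each line in direction $d$, the permutation $\sigma=\pi^{r,1}_{i_1}\circ\dots\circ\pi^{r,d-1}_{i_{d-1}}$ is constant and is determined by earlier passes. Place a copy of the gadget on the line. Its element $(i,y)$ stands for the \emph{block} of live variables with $\mathbf i$ on the line, $i_d=i$ and $y_r=\sigma(y)$. A gadget row stands for the union of its blocks.
\item[(d)] Present batch $R_0$ on all lines, then $R_1$ on all lines, and so on.
\end{itemize}
\end{quote}

\begin{lemma}\label{lem:compose}
Suppose the gadget has size $M$ and strength $\gamma$. Then the composed instance has $L^gq^h2^P$ variables and at most $PL^{g-1}M$ rows, and every randomized algorithm has competitive ratio at least $P\gamma/3$ on such instances.
\end{lemma}
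\begin{proof}
The two counts are immediate. To bound $\opt$, fix a color $y^\circ$. For each $\mathbf i$, buy the variable with $\mathbf z=\zeta$ and
\[ y_r=\pi^{r,1}_{i_1}\circ\dots\circ\pi^{r,g}_{i_g}(y^\circ)\qquad\text{for all } r\in[h]. \]
On a line in direction $d$ we have $y_r=\sigma(\pi^{r,d}_{i_d}(y))$ for a color $y$ that does not depend on $i_d$. So in every copy of the gadget these variables meet all blocks of one transversal. Hence $\opt\le L^g$.

Now fix a pass and a line. Let $X_j$ be the set of blocks that contain a bought variable once batch $j$ has been presented on all lines. This chain satisfies the conditions in the definition of strength. The blocks of a pass are pairwise disjoint, and there are $L^{g-1}$ lines. So at the end of each pass, the expected number of bought live variables is at least $\gamma L^g$.

A variable bought in pass $p'$ is live in pass $p\ge p'$ with conditional probability at most $2^{-\min\{p-p',\omega\}}$. The sum of these probabilities over $p$ is at most $2+P2^{-\omega}\le3$. Thus three times the expected cost is at least $P\gamma L^g$.
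\end{proof}

\subsection{A Gadget with Two Slots}

Fix $s\ge1$. The colors are the vectors in $\mathbb F_2^s$, and $\xi\in\mathbb F_2^s$. Let $\pi_1(y)=y$ and $\pi_2(y)=y+\xi$.

For each $0\le j<s$, fix a family $\mathcal A_j$ of at most $8^s$ subsets of $\mathbb F_2^j$ with the following property: for any disjoint $Y_1,Y_2\subseteq\mathbb F_2^j$ with $|Y_1|+|Y_2|\le s$, some $A\in\mathcal A_j$ avoids $Y_1$ and contains $Y_2$. Random sets give such a family, as in the disjointness protocol of~\cite{HW}. Indeed, one random set works for a given pair with probability at least $2^{-s}$, there are at most $2^{s(s+1)}$ pairs, and $2^{s(s+1)}\exp(-4^s)<1$.

For $0\le j<s$, batch $R_j$ consists of the rows
\[ \{(1,y):y_{\le j}\in A\}\ \cup\ \{(2,y):(y+\xi)_{\le j}\notin A\},\qquad A\in\mathcal A_j . \]
Every transversal meets each of these rows. Over all values of $\xi$, at most $16^s$ different rows can occur.

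\begin{lemma}\label{lem:pair}
This $(2,2^s)$-gadget has strength $s/4$.
\end{lemma}
\begin{proof}
Define the \emph{$j$-signature} of $(1,y)$ to be $y_{\le j}$, and that of $(2,y)$ to be $(y+\xi)_{\le j}$. Suppose $|X_j|\le s$. Then $X_j$ contains two elements, one in each slot, with the same $j$-signature. Otherwise, taking $Y_1$ and $Y_2$ to be the sets of $j$-signatures in the two slots, we would find a row of $R_j$ that misses $X_j$.

Fix such a pair before $\xi_{j+1}$ is tossed, and call batch $j$ \emph{lucky} if the $(j+1)$-signatures of the pair differ. If $|X_j|>s$, call batch $j$ lucky if $\xi_{j+1}=0$. In both cases the batch is lucky with probability $1/2$.

Let $X=X_{s-1}$ be the final set, and suppose $|X|\le s$. The number of distinct $j$-signatures in $X$ is non-decreasing in $j$, and it increases strictly from $j$ to $j+1$ whenever batch $j$ is lucky. So $|X|$ is at least the number of lucky batches. This also holds when $|X|>s$. Hence $\E|X|\ge s/2$.
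\end{proof}

\begin{theorem}\label{thm:known}
Fix $\eps>0$. Let $m$ be large and $m^\eps\le n\le2^{m^{1/2-\eps}}$. Then every randomized algorithm for unweighted online set cover with $n$ sets and $m$ elements has competitive ratio $\Omega(\eps\log m\log n)$, even in the known-instance model.
\end{theorem}
\begin{proof}
Apply Lemma~\ref{lem:compose} to the two-slot gadget with
\[ g=s=\Big\lfloor\frac\eps3\log m\Big\rfloor,\qquad h=\Big\lfloor\frac{\log n}{3s}\Big\rfloor\ge1. \]
There are at most $2^{3sh}\le n$ variables, and $\frac16\log n\le P\le\log n$. The ratio is at least $Ps/12=\Omega(\eps\log m\log n)$.

It remains to count the rows that could ever be presented. Such a row is determined by the pass ($P$ choices), the line ($2^{s-1}$), the bits of $\zeta$ that define liveness (at most $2P$), the permutation $\sigma$, and the gadget row (at most $16^s$). Here $\sigma$ is a translation, so it has at most $2^s$ values. All rows therefore come from a fixed list of length at most $P^264^s\le m^{1-2\eps}m^{2\eps}=m$. This list may be given to the algorithm in advance.
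\end{proof}

\subsection{A Gadget for Instances with Few Variables}\label{sec:tree}

The two-slot gadget needs exponentially many colors in its strength. To handle $n=m^{o(1)}$, we adapt the inner instance of Levin~\cite{Levin}, which labels a binary tree by variables, reveals a random path, and presents cuts of the tree as rows. Our version has $q$ disjoint solutions, one per color. A row must now cut $q$ trees at once, so we sample the rows instead of listing them.

Let $L$ be a sufficiently large power of two, $q=L^8$ and $s=\lfloor L^2/320\rfloor$. Number the slots $0,\dots,L-1$. The \emph{nodes} are the binary strings of length less than $L$, and $\xi\in\{0,1\}^{L-1}$ is a random leaf.

Each node $v$ carries a permutation $\tau_v$ of $[q]$, chosen in Claim~\ref{cl:sparse} below. A \emph{pair} $(y,v)$ consists of a color and a node. Its children are $(y,v0)$ and $(y,v1)$, and its \emph{label} is the element $(|v|,\tau_v(y))$ of the ground set. We set $\pi_i=\tau_{\xi_{\le i}}$. Thus a transversal consists of the labels of one color along the path to $\xi$.

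For a subset $X$ of the ground set and a node $u$, let $F(X,u)$ be the set of pairs $(y,v)$ such that $v$ extends $u$ and all labels of color $y$ on the path from $u$ to $v$, endpoints included, lie in $X$. Also define
\[ G(X,\xi)=\bigcup_jF(X,\xi_{\le j}),\qquad \mathrm{wt}_j(X)=\sum_{d\ge0}2^{-d}\,|X\cap\text{slot }(j+d)| . \]
We need two claims, which are proved after the next lemma.

\begin{cl}\label{cl:sparse}
The permutations $\tau_v$ can be chosen so that $|G(X,\xi)|<10s$ for every leaf $\xi$ and every $X$ with $|X|\le s$.
\end{cl}

\begin{cl}\label{cl:batch}
For each node $u$ of length $j<L/2$, there is a family $R(u)$ of at most $\lceil e^{4L}\rceil$ rows with the following properties. If $\xi$ extends $u$, then every transversal meets all these rows. If $X$ meets all these rows, then $\mathrm{wt}_j(X)>L$ or $|F(X,u)|\ge L/2$.
\end{cl}

The batches of the gadget are $R_j=R(\xi_{\le j})$ for $0\le j<L/2$.

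\begin{lemma}\label{lem:tree}
This $(L,L^8)$-gadget has size at most $e^{5L}$ and strength $L/640$.
\end{lemma}
\begin{proof}
The size bound is clear. Let $F_j=F(X_j,\xi_{\le j})$. Call batch $j$ \emph{lucky} if $\xi_{j+1}$ selects the child whose subtree holds fewer pairs of $F_j$, with ties broken in favor of $0$. These events are independent fair coin tosses. So with probability at least $1/2$, at least $L/4$ batches are lucky. We show that in this case the final set $X$ has more than $s$ elements.

Suppose $|X|\le s$. Then $\sum_j\mathrm{wt}_j(X_j)\le2s$, so at most $2s/L\le L/8$ batches have $\mathrm{wt}_j(X_j)>L$. By Claim~\ref{cl:batch}, at least $L/8$ lucky batches have $|F_j|\ge L/2$.

For each of them, at least $L/4$ pairs of $F_j$ lie at nodes that extend $\xi_{\le j}$ but not $\xi_{\le j+1}$. These sets of pairs are disjoint for different $j$, and all lie in $G(X,\xi)$. Hence $|G(X,\xi)|\ge L^2/32\ge10s$, contradicting Claim~\ref{cl:sparse}.

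It follows that $\E|X|\ge(s+1)/2\ge L^2/640$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:sparse}]
Choose the $\tau_v$ independently and uniformly. Suppose $|X|\le s$ and $|G(X,\xi)|\ge10s$. Pairs on the path to $\xi$ have distinct labels, so at most $s$ of them lie in $G(X,\xi)$. Every other pair of $G(X,\xi)$ has its parent in $G(X,\xi)$. By repeatedly deleting childless pairs off the path, we obtain a set $G'$ of exactly $10s$ pairs that has these two properties and has all its labels in $X$.

We take a union bound over $(\xi,X,G')$. There are at most $2^L$ choices for $\xi$. There are at most $(Lq+1)^s$ choices for $X$, and as many for the pairs of $G'$ on the path. The rest of $G'$ is described by two bits per pair, which say which of its children are present.

At any node, $t$ given colors all receive labels in $X$ with probability at most $(s/q)^t$, independently of the other nodes. The total probability is therefore at most
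\[ 2^L(Lq+1)^{2s}(4s/q)^{10s}\le2^L\,L^{20s}\,L^{-60s}<1.\qedhere \]
\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:batch}]
Generate a random row as follows. Declare each non-leaf pair \emph{open} independently with probability $1/4$, and declare all other pairs \emph{closed}. For each color and each path from $u$ to a leaf, put the label of the first closed pair on the path into the row. If $\xi$ extends $u$, every transversal meets this row.

Fix $X$ with $\mathrm{wt}_j(X)\le L$ and $|F(X,u)|<L/2$, and write $F=F(X,u)$. We show that the row misses $X$ with probability at least $e^{-3L}$. Different colors behave independently.

First consider the colors $y$ with $(y,u)\in F$. The set $F$ contains no leaf pair, since a path from $u$ to a leaf has more than $L/2$ nodes. Suppose that all pairs of $F$ are open and all their children outside $F$ are closed. The labels of those children are not in $X$, so these colors contribute no element of $X$ to the row. This happens with probability at least $\big(\frac14\cdot\frac9{16}\big)^{|F|}\ge e^{-L}$.

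For any other color $y$, let $f_y$ be the probability that it contributes an element of $X$. This requires $(y,u)$ to be open, so $f_y\le1/4$. A pair at distance $d$ below $u$ is reached with probability $4^{-d}$. Each element of slot $j+d$ is the label of exactly $2^d$ such pairs, one at each node. Hence $\sum_yf_y\le\mathrm{wt}_j(X)\le L$, and $\prod_y(1-f_y)\ge e^{-2L}$.

Now sample $\lceil e^{4L}\rceil$ independent rows. The set $X$ meets all of them with probability at most $\exp(-e^L)$. There are only $2^{L^9}$ sets $X$, so for large $L$ some outcome works for all of them.
\end{proof}

\begin{theorem}\label{thm:mn}
Let $m$ be large, $n\ge(\log m)^{10}$ and $\log n\le m$. Every randomized algorithm for unweighted online set cover with $n$ sets and $m$ elements has competitive ratio
\[ \Omega\Big(\log n\cdot\log\Big(2+\frac m{\log n}\Big)\cdot\min\Big\{1,\ \frac{\log n}{(\log\log m)^2}\Big\}\Big). \]
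If $(\log\log m)^2\le\log n\le m$, then the optimal ratio is $\Theta(\log n\cdot\log(2+m/\log n))$, both for set cover and for CIPs.
\end{theorem}
\begin{proof}
If $m/\log n$ is below a suitable constant, we only need the bound $\Omega(\log n)$. It follows from Lemma~\ref{lem:compose} with $g=1$ and $h=\lfloor\log n\rfloor$, applied to the gadget with one element and one row.

Otherwise, let $L$ be the largest power of two with $e^{6L}\le m/\log n$, and let $W=\log L\le\log\log m$. Apply Lemma~\ref{lem:compose} to the gadget of Lemma~\ref{lem:tree}, with
\[ h=\Big\lfloor\frac{\log n}{10W}\Big\rfloor\ge1,\qquad g=\min\{h,W\}. \]
The number of variables is $L^gL^{8h}2^{gh}\le L^{10h}\le n$. The number of rows is at most $\log n\cdot2^{W^2}e^{5L}\le\log n\cdot e^{6L}\le m$. The ratio is at least $ghL/1920$. Since
\[ L=\Omega\big(\log(2+m/\log n)\big)\qquad\text{and}\qquad gh=\Omega\big(\min\{\log n,\ (\log n)^2/W^2\}\big), \]
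the lower bound follows.

For large $m$, the condition $\log n\ge(\log\log m)^2$ implies $n\ge(\log m)^{10}$. The matching upper bound is Theorem~\ref{thm:upper} with $k=n$ and $\ell=m$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AAABN} N.~Alon, B.~Awerbuch, Y.~Azar, N.~Buchbinder, and J.~Naor. The online set cover problem. \emph{SIAM J. Comput.}, 39(2), 2009.

\bibitem{AGKP} K.~Anand, R.~Ge, A.~Kumar, and D.~Panigrahi. Online algorithms with multiple predictions. arXiv:2205.03921, 2022.

\bibitem{BD} P.~Berman and B.~DasGupta. Approximating the online set multicover problems via randomized winnowing. \emph{Theoret. Comput. Sci.}, 2008. arXiv:1102.4005.

\bibitem{BN} N.~Buchbinder and J.~Naor. Online primal-dual algorithms for covering and packing. \emph{Math. Oper. Res.}, 34(2):270--286, 2009.

\bibitem{CFLP} R.~Carr, L.~Fleischer, V.~Leung, and C.~Phillips. Strengthening integrality gaps for capacitated network design and covering problems. In \emph{SODA}, pages 106--115, 2000.

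\bibitem{CQ} C.~Chekuri and K.~Quanrud. On approximating (sparse) covering integer programs. arXiv:1807.11538, 2018.

\bibitem{CHS} A.~Chen, D.~Harris, and A.~Srinivasan. Partial resampling to approximate covering integer programs. arXiv:1507.07402, 2015.

\bibitem{DN} I.~Doron-Arad and J.~Naor. A tight $\widetilde\Omega(\sqrt m)$ information-theoretic lower bound for randomized online set cover. arXiv:2609.12183, 2026.

\bibitem{GN} A.~Gupta and V.~Nagarajan. Approximating sparse covering integer programs online. arXiv:1205.0175, 2012.

\bibitem{HW} J.~H{\aa}stad and A.~Wigderson. The randomized communication complexity of set disjointness. \emph{Theory of Computing}, 3:211--219, 2007.

\bibitem{KPP} H.~Kellerer, U.~Pferschy, and D.~Pisinger. \emph{Knapsack Problems}. Springer, 2004.

\bibitem{Korman} S.~Korman. On the use of randomization in the online set cover problem. M.Sc.\ thesis, Weizmann Institute of Science, 2004.

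\bibitem{KY} C.~Koufogiannakis and N.~Young. Greedy $\Delta$-approximation algorithm for covering with arbitrary constraints and submodular cost. In \emph{ICALP}, pages 634--652, 2009.

\bibitem{Levin} R.~Levin. An $\tilde\Omega(\log n\log m)$ information-theoretic lower bound for randomized online set cover. arXiv:2609.20610, 2026.

\bibitem{TZ} Z.~G. Tang and Y.~Zhang. A tight bound on online vertex cover under edge arrivals. arXiv:2608.04994, 2026.

\end{thebibliography}

\appendix
\section{Estimates for $U$ and $V$}\label{app}

We prove~\eqref{eq:est}. By symmetry it is enough to bound $k/V$. Recall that $k,\ell\ge3$ and $U,V\ge1$.

For the lower bound, $V\le\ln(e+\ell)\le2\ln\ell$. Hence $k/V\ge k/(2\ln\ell)=(e^U-e)/2$.

For the upper bound, the definitions give $\ln\ell\le V+\ln\ln k$ and $\ln k\le U+\ln\ln\ell\le U(1+\ln\ln\ell)$. Therefore
\[ \ln\ell\le V+\ln U+\ln(1+\ln\ln\ell)\le V+\ln U+\tfrac12\ln\ell . \]
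So $\ln\ell\le2(V+\ln U)\le2UV$, and
\[ \frac kV=\frac k{\ln\ell}\cdot\frac{\ln\ell}V\le2Ue^U. \]

\end{document}
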